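\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}

\title[Binomial coefficients and slicing on tori]{Binomial coefficients coprime to a given integer and Furstenberg's slicing problem on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any two distinct primes $p,q$ we find the growth exponent of the number of entries coprime to $pq$ in the first $N$ rows of Pascal's triangle. For example,
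\[
\#\Big\{0\le k\le n<N:\ \gcd\Big(\binom nk,6\Big)=1\Big\}=N^{\log_2 3+\log_3 6-2+o(1)}.
\]
We also prove the expected upper bound for every modulus. The main step is a solution of Furstenberg's slicing problem for $\times b$ invariant subsets of tori of any dimension. We give an exact formula, in terms of subtori, for the largest slices of a product of such sets in an arbitrary direction.
\end{abstract}

\maketitle

\section{Introduction}

Most of this paper concerns slices of invariant sets. We begin with the counting problem that leads to them.

\begin{defn}
For integers $D\ge2$ and $N\ge1$, let $F_D(N)$ be the number of pairs $0\le k\le n<N$ such that $\binom nk$ is coprime to $D$.
\end{defn}

\begin{ques}
How fast does $F_D(N)$ grow?
\end{ques}

By Kummer's theorem, a prime $p$ does not divide $\binom{x+y}{x}$ if and only if $x$ and $y$ can be added in base $p$ without carries. Let $\cG_p\subset\Z_{\ge0}^2$ be the set of such pairs $(x,y)$. There are $p(p+1)/2$ allowed pairs of digits, which gives the classical estimate (see \cite{Fi})
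\[
F_p(N)\asymp N^{s_p},\qquad s_p=\frac{\log (p(p+1)/2)}{\log p}\in(3/2,2).
\]
Singmaster \cite{Si} showed that every integer divides almost all binomial coefficients. When $D$ has several prime factors, we have trivially
\[
N\le F_D(N)\le\min_{p\mid D}F_p(N).
\]
The first non-trivial bound in this situation was obtained only recently, by Jelinek \cite{Je}, for $D=6$.

The answer can be guessed in the way Pomerance \cite{Po} treats central binomial coefficients. A random point of $[0,N)^2\cap\Z^2$ lies in $\cG_p$ with probability about $N^{s_p-2}$, and different primes ought to behave independently. The edges of the triangle always contribute. So we put
\[
\sigma(D)=\max\Big\{1,\ 2-\sum_{p\mid D}(2-s_p)\Big\}.
\]

\begin{conj}\label{CONJ}
For every $D\ge 2$ we have $F_D(N)=N^{\sigma(D)+o(1)}$ as $N\to\infty$.
\end{conj}

We prove the upper bound for all $D$, and the whole statement for two primes.

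\begin{thm}\label{MAIN}
Let $D\ge2$ be an integer.
\begin{enumerate}
\item For each $\epsilon>0$ we have $F_D(N)=O(N^{\sigma(D)+\epsilon})$.
\item If $D$ has exactly two prime factors $p,q$, then $F_D(N)=N^{s_p+s_q-2+o(1)}$.
\end{enumerate}
\end{thm}

Thus $F_6(N)=N^{1.2158\ldots+o(1)}$ and $F_{30}(N)=N^{1+o(1)}$. We do not prove the lower bound when $D$ has at least three prime factors and $\sigma(D)>1$. The smallest such modulus is $105$.

\section{Proof of Theorem \ref{MAIN}(1): Furstenberg's problem on tori}

We identify a closed subset of $\T^d$ with its preimage in $[0,1]^d$, and call it $\times b$ invariant if $x\mapsto bx \bmod \Z^d$ maps it into itself. For a linear subspace $U$, let $\pi_U$ be the orthogonal projection with \emph{kernel} $U$. Let $N(X,\delta)$ be the least number of cubes of side $\delta$ that cover $X$.

\begin{defn}
For a bounded set $X$, put
\[
N_U(X,\delta)=\sup_z N\big(\{x\in X:|\pi_Ux-z|\le\delta\},\delta\big),\qquad
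\dim_UX=\limsup_{\delta\to0}\frac{\log N_U(X,\delta)}{-\log\delta}.
\]
\end{defn}

Every slice $X\cap(x+U)$ has upper box dimension at most $\dim_UX$.

Let $E=\R^{d_1}\times\dots\times\R^{d_r}$, where $r\ge1$. We call $R\subset E$ a \emph{split rational} subspace if $R=R_1\times\dots\times R_r$ and each $R_i\subset\R^{d_i}$ is spanned by integer vectors. These subspaces correspond to products of subtori. Our central result says that they are the only source of large slices.

\begin{thm}\label{DYN}
Let $b_1,\dots,b_r\ge2$ be integers with $\log b_i/\log b_j\notin\mathbb Q$ for $i\ne j$. Let $A_i\subset\T^{d_i}$ be non-empty, closed and $\times b_i$ invariant. Then for every subspace $U\subset E$,
\begin{equation}\label{formula}
\dim_U(A_1\times\dots\times A_r)=\max_R\Big\{\sum_{i=1}^r\dim_{R_i}A_i-\dim R+\dim(R\cap U)\Big\},
\end{equation}
where $R$ ranges over the split rational subspaces. Moreover, if $\gamma$ denotes this number and $\epsilon>0$, then
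\[
N_U(t_1A_1\times\dots\times t_rA_r,\delta)=O(\delta^{-\gamma-\epsilon})
\]
uniformly in $t_i\in[1,b_i)$ and $\delta\in(0,1)$.
\end{thm}

When all $d_i$ equal $k$, write $\Delta_V=\{(v,\dots,v):v\in V\}$ for $V\subset\R^k$, and $\Delta=\Delta_{\R^k}$. Slices parallel to $\Delta$ are intersections of translates.

\begin{cor}\label{INT}
If $A_1,\dots,A_r\subset\T^k$ are as above, then
\[
\dim_\Delta(A_1\times\dots\times A_r)=\max_V\Big\{\sum_{i=1}^r\dim_VA_i-(r-1)\dim V\Big\},
\]
where $V$ ranges over the rational subspaces of $\R^k$. In particular, this number bounds the upper box dimension of $A_1\cap\dots\cap A_r$.
\end{cor}

\begin{proof}
We have $R\cap\Delta=\Delta_V$ with $V=\bigcap R_i$. By \eqref{mono} below, replacing each $R_i$ by $V$ does not decrease the expression in \eqref{formula}.
\end{proof}

For $k=1$ and $r=2$ this is Furstenberg's intersection conjecture \cite{Fu}, proved by Shmerkin \cite{Sh} and Wu \cite{Wu}; see also \cite{Au}. Slices of products of more subsets of the circle were studied by Shmerkin \cite{Sh}, Yu \cite{Y}, and Corso and Shmerkin \cite{CS}. An extension to subspaces of any dimension, still with all $d_i=1$, was suggested in \cite{Y}. The case $r=1$, $d_1=2$ follows from \cite{Sh}. Theorem \ref{DYN} allows factors of any dimension and puts no Diophantine or genericity condition on $U$.

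Our plan is that of \cite{Y}. There, a problem on digits in several bases is turned into a uniform estimate for slices, and zooming into a slice drives a torus rotation. The orbit closure of this rotation is unknown, but pairwise independence of the bases already makes the resulting family of directions sufficiently curved. The count of directions in \cite{Wu,Y} gains one dimension, whereas we need two even for $D=6$. We therefore replace it by entropy growth under convolution. That method is due to Hochman \cite{Ho1,Ho2}, and Jordan and Rapaport \cite{JR} adapted it to ergodic measures. Section \ref{growth} is a self-contained version of their arguments, combined with the local entropy averages of \cite{HS}. In Section \ref{rational} we use the rotation and a descent on dimension to find $R$.

\begin{proof}[Proof of Theorem \ref{MAIN}(1) based on Theorem \ref{DYN}]
Let $G_p$ be the closure of $\bigcup_{k}p^{-k}(\cG_p\cap[0,p^k)^2)$. This gasket has box dimension $s_p$, and its image $A_p$ in $\T^2$ is $\times p$ invariant. For each of the $r$ primes $p\mid D$, choose $t_p\in[1,p)$ so that $t_pN$ is a power of $p$. If $v=(k,n-k)$ comes from a pair counted by $F_D(N)$, then $v/N\in t_pA_p$ for every $p\mid D$. Hence
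\[
F_D(N)\ll N_\Delta\Big(\prod_{p\mid D}t_pA_p,\ 1/N\Big).
\]
In Corollary \ref{INT}, the subspace $V=0$ contributes $0$, a line contributes at most $1$, and $\R^2$ contributes $\sum s_p-2(r-1)$. So the maximum is at most $\sigma(D)$, and the uniform bound of Theorem \ref{DYN} applies.
\end{proof}

\section{Preliminaries}

Let $d=\dim E$. Fix an integer $\Lambda\ge2$ coprime to $b_1\cdots b_r$ and put $\lambda=1/\Lambda$. From now on, $\log$ and all entropies are taken to base $\Lambda$.

\subsection{Invariant sets and slices}\label{easy}
For $U\subset W$, the pigeonhole principle gives
\begin{equation}\label{mono}
\dim_UX\le\dim_WX\le\dim_UX+\dim W-\dim U.
\end{equation}
If $X$ is $\times b$ invariant, then magnifying $b$-adic cubes shows that $N_U(X,b^{-k-l})\ll N_U(X,b^{-k})N_U(X,b^{-l})$. So the upper limit defining $\dim_UX$ is a limit. It follows that $A=\prod A_i$ satisfies $\dim_RA=\sum\dim_{R_i}A_i$. By \eqref{mono},
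\[
\dim_UA\ge\dim_{U\cap R}A\ge\dim_RA-\dim R+\dim(R\cap U).
\]
This proves the inequality $\ge$ in \eqref{formula}.

\subsection{Entropy}
Let $[x]_n$ be the cube of the standard grid of side $\lambda^n$ that contains $x$. For a random vector $X$ with law $\mu$, write $H_n(X)=H_n(\mu)=H([X]_n)$ and $H_{n|u}=H_n-H_u$.

The function $H_{u+m|u}$ is concave and takes values in $[0,dm]$. It changes by $O(1)$ if the measure is translated, or if each point is moved by $O(\lambda^{u+m})$. Telescoping gives
\begin{equation}\label{tel}
H_M(\mu)-H_0(\mu)=\frac1m\sum_{u=0}^{M-1}H_{u+m|u}(\mu)+O(m).
\end{equation}
We also use the Kaimanovich--Vershik inequality in the following form \cite[Section 4]{Ho1}, \cite{Ho2}. For compactly supported probability measures $\xi,\nu$,
\begin{equation}\label{KV}
H_M(\xi^{*k}*\nu)-H_M(\nu)\le k\big(H_M(\xi*\nu)-H_M(\nu)\big)+O(k).
\end{equation}

\subsection{Torus rotations}
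Let $\vartheta=(1/\log b_1,\dots,1/\log b_r)$. All its coordinates are irrational. The ergodic measures of the rotation by $\vartheta$ on $\T^r=[0,1)^r$ are the Haar measures of the cosets of $\Gamma=\overline{\Z\vartheta}$. The next lemma plays the role of the curvature argument in \cite[Section 5]{Y}.

\begin{lem}\label{ROT}
Let $\tau$ be distributed according to one of these measures.
\begin{enumerate}
\item For $i\ne j$, the law of $b_j^{\tau_j}/b_i^{\tau_i}$ has a bounded density.
\item Uniformly in $c_1,\dots,c_r\in E$ and $\delta>0$,
\[
\PP\Big(\Big|\sum_i b_i^{\tau_i}c_i\Big|<\delta\max_i|c_i|\Big)\ll\delta^{1/r}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
The tangent space of $\Gamma$ is rational. Since $\vartheta_i\notin\mathbb Q$, it contains a rational vector $u$ with $u_i\ne0$, and then $u_i\ln b_i\ne u_j\ln b_j$ for all $j\ne i$. So for a generic tangent vector $u$, the numbers $\beta_i=u_i\ln b_i$ are distinct.

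The law of $\tau$ is invariant under $\tau\mapsto\tau+xu$. It is therefore enough to prove both claims along each path $\tau+xu$, $0\le x\le1$. Such a path consists of $O(1)$ segments in $[0,1)^r$. On each segment, $\ln(b_j^{\tau_j}/b_i^{\tau_i})$ is linear with slope $\beta_j-\beta_i$. This gives (1).

For (2), apply a linear functional and normalize, so that $c_i\in\R$ and $\max|c_i|=1$. On a segment the sum is $\sum c_i'e^{\beta_ix}$ with $|c_i'|\asymp|c_i|$. Its derivatives up to order $r$ are bounded. By the Vandermonde determinant, at every point one of the derivatives of order $0,\dots,r-1$ is bounded away from zero. So the segment splits into $O(1)$ intervals on each of which a fixed one of these derivatives is bounded away from zero. The usual sublevel set estimate gives (2).
\end{proof}

\subsection{Rational subspaces}\label{cramer}
We say that $R$ has \emph{height at most $B$} if it is spanned by integer vectors of length at most $B$. Cramer's rule gives two facts. If these vectors satisfy $|\pi_Wv|\le\epsilon$, then $\|\pi_W|_R\|\le dB^d\epsilon$. The intersection of two subspaces of height at most $B$ has height at most $(2B)^{O(1)}$.

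\subsection{Corners in Pascal's triangle}
This subsection is used only in Section \ref{LOWER}. Fix primes $p\ne q$. A \emph{$p$-triangle} with vertex $p^kv$ and side $p^k$ is a set
\[
p^k\big(v+\{(x,y):x,y\ge0,\ x+y\le1\}\big),\qquad v\in\cG_p,\ k\in\Z.
\]
For each $l<k$, all three of its edges are lined with $p$-triangles of side $p^l$.

\begin{defn}
A point $P$ is a corner of size $\rho$ if $P+[0,\rho]\times\{0\}$ lies in the bottom edge of a triangle of one of the primes $p,q$, and $P+\{0\}\times[0,\rho]$ lies in the left edge of a triangle of the other.
\end{defn}

A corner of size $\rho$ is also a corner of every smaller size. For a corner of size $1$, both triangles have integer vertices, so the corner is an integer point. The integer points of a bottom or left edge of such a $p$-triangle belong to $\cG_p$, except possibly for the far endpoint. Hence \emph{every corner of size $1$ lies in $\cG_p\cap\cG_q$}.

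\begin{lem}\label{THREE}
There is $c=c(p,q)>0$ such that within distance $2\rho$ of any corner of size $\rho$ there are three corners of size $c\rho$ that do not lie in a common strip of width $c\rho$.
\end{lem}

\begin{proof}
Use coordinates centred at the corner, and suppose that its horizontal arm belongs to a $p$-triangle. We will find a corner $(x,y)$ of size $\gg\rho$ with $\rho\ll x\le\rho$ and $0\le y\le x/4$. Exchanging the coordinates and the primes gives another one, and the original corner is the third. Put $\eta=1/(16pq)$.

Suppose that there are $q$-triangles of side $b$ with vertices $(x_0,y_0-b)$ and $(x_1,y_0)$, where $0<y_0\le b$ and $x_0,x_1\in[0,\rho-b]$.
\begin{itemize}
\item[(a)] If $y_0\ge\eta b$, then $(x_0,0)$ is a corner of size $\eta b$.
\item[(b)] If $y_0<\eta b$, take a power $a$ of $p$ in $(b/4p,b/4]$. One of the $p$-triangles of side $a$ standing on the horizontal arm has vertex $(x,0)$ with $x-x_1\in[b/4,b/2]$. Then $(x,y_0)$ is a corner of size $\eta b$.
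\end{itemize}

First take $b\in(\rho/2q,\rho/2]$ and two consecutive triangles along the vertical arm, so that $x_0=x_1=0$. In case (b) we are done. In case (a), the hypotenuse of the lower triangle meets the horizontal arm at $(y_0,0)$. Line this hypotenuse with $q$-triangles of side $b'\in(y_0/10q,y_0/10]$, and apply the alternative to the one at height $0$ and the one above it. Either case gives a corner of size $\eta b'$ in $[0.8y_0,1.1y_0]\times[0,0.1y_0]$.
\end{proof}

\section{Proof of Theorem \ref{DYN}}

\subsection{The zooming system}
Let
\[
\Omega=[0,1]^r\times\prod_{i=1}^r\big(\{0,\dots,b_i-1\}^{d_i}\big)^{\Z},
\]
with points $\omega=(\tau,(\omega_{i,k}))$. Put $k_i(n)=\lfloor\tau_i+n\vartheta_i\rfloor$. The map $T$ rotates $\tau$ by $\vartheta$ and shifts the $i$th sequence $k_i(1)$ places to the left. Define
\[
Y=\Big(b_i^{\tau_i}\sum_{k\ge1}\omega_{i,k}b_i^{-k}\Big)_{i\le r}\in E.
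\]
Let $w_n$ be the list of digits $\omega_{i,k}$ with $1\le k\le k_i(n)$, and let $S_n$ be the corresponding truncation of $Y$. Then
\begin{equation}\label{zoom}
Y=S_n+\lambda^n\,Y\circ T^n.
\end{equation}
Given $\tau$, each of $w_n$ and $[Y]_n$ determines the other up to $O(1)$ possibilities. The \emph{past} $\cP$ is the $\sigma$-algebra generated by $\tau$ and the digits with $k\le0$.

Let $\PP$ be a $T$-invariant probability measure, and put
\[
f_n(U)=H(w_n\mid[\pi_UY]_n,\tau).
\]
By \eqref{zoom} we have $f_{n+m}(U)\le f_n(U)+f_m(U)+O(1)$, uniformly in $U$. Hence $f(U)=\lim f_n(U)/n$ exists, and $nf(U)\le f_n(U)+O(1)$.

The chain rule and martingale convergence give $H(w_n\mid\cP)=nf(E)$. In terms of mutual information,
\begin{equation}\label{indep}
I(w_n;\cP\mid\tau)=o(n).
\end{equation}
Therefore $h(U):=f(E)-f(U)$ satisfies
\[
h(U)=\lim_{n\to\infty}\frac1nH_n(\pi_UY\mid\tau)=\lim_{n\to\infty}\frac1nH_n(\pi_UY\mid\cP).
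\]
The $\sigma$-algebras $T^{-n}\cP$ increase to the Borel $\sigma$-algebra, so invariant sets are $\cP$-measurable up to null sets. The last formula then shows that $h(U)$ and $f(U)$ are the averages of their values on the ergodic components of $\PP$.

We need three more properties:
\begin{align}
&0\le f(W)-f(U)\le\dim W-\dim U\quad\text{if }U\subset W,\label{f1}\\
&f(U\cap W)\ge f(U)+f(W)-f(U+W),\label{f2}\\
&\limsup_k f(U_k)\le f(W)\quad\text{if }\|\pi_W|_{U_k}\|\to0.\label{f3}
\end{align}
The first is immediate. The second is submodularity of entropy, since $\pi_UY$ and $\pi_WY$ each determine $\pi_{U+W}Y$ linearly and together determine $\pi_{U\cap W}Y$. For the third, $\|\pi_W|_{U_k}\|\le\lambda^n$ implies $f_n(U_k)\le f_n(W)+O(1)$.

The next two subsections prove the following form of Theorem \ref{DYN} for measures.

\begin{thm}\label{ERG}
If $\PP$ is ergodic, then for every subspace $U$ there is a split rational subspace $R$ such that
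\[
f(U)=f(U\cap R)=f(R)-\dim R+\dim(R\cap U).
\]
\end{thm}

Fix an ergodic $\PP$. Among the subspaces $W\supset U$ with
\begin{equation}\label{sat}
f(W)-f(U)=\dim W-\dim U,
\end{equation}
choose one of largest dimension. It is enough to find a split rational $R\subset W$ with $f(R)=f(W)$. Indeed, since $W\supset U+R$, we then get from \eqref{sat} and \eqref{f1} that
\[
f(U)\le f(R)-\dim R+\dim(R\cap U)\le f(U\cap R)\le f(U).
\]
We may assume that $W\ne E$. Put $\alpha=h(W)$. The maximality of $W$ gives
\begin{equation}\label{unsat}
h(W+\ell)>\alpha-1\quad\text{for every line }\ell\subset W^\perp.
\end{equation}

\subsection{Entropy growth}\label{growth}
Let $\nu_\omega$ be the conditional law of $\pi_WY$ given $\cP$, and write $\lambda^u\nu$ for the image of $\nu$ under scaling by $\lambda^u$. By \eqref{zoom}, $\nu_\omega$ is the conditional average, given $\cP$, of translates of $\lambda^u\nu_{T^u\omega}$. So for every compactly supported probability measure $\zeta$, concavity gives
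\begin{equation}\label{local}
H_{u+m|u}(\zeta*\nu_\omega)\ge\EE\big[H_{u+m|u}(\zeta*\lambda^u\nu_{T^u\omega})\mid\cP\big]-O(1).
\end{equation}

\begin{lem}\label{CONC}
As $M\to\infty$, $H_M(\nu_\omega)/M\to\alpha$ in probability. Moreover, there is $c>0$ such that with probability tending to $1$,
\[
H_M(\pi_\ell\nu_\omega)\ge(\alpha-1+c)M\quad\text{for all lines }\ell\subset W^\perp.
\]
\end{lem}

\begin{proof}
Combine \eqref{tel}, \eqref{local} with $\zeta=\delta_0$, and the mean ergodic theorem. For fixed $m$ we find that, with probability tending to $1$,
\[
H_M(\nu_\omega)/M\ge\big(\EE H_m(\nu_\omega)-O(1)\big)/m.
\]
The right side tends to $\alpha$ as $m\to\infty$. The left side is bounded and its mean tends to $\alpha$. This proves the first claim.

Now fix a line $\ell_0$. For $\ell$ within angle $\lambda^m$ of $\ell_0$ we have $H_m(\pi_\ell\nu_\omega)=H_m(\pi_{\ell_0}\nu_\omega)+O(1)$. The same argument therefore bounds $H_M(\pi_\ell\nu_\omega)/M$ below by $(\EE H_m(\pi_{\ell_0}\nu_\omega)-O(1))/m$, for all these $\ell$ at once. By \eqref{unsat}, this bound exceeds $\alpha-1$ for a suitable $m$. Finitely many such neighbourhoods cover all lines.
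\end{proof}

\begin{lem}\label{INC}
For each $\epsilon>0$ there is $\delta>0$ such that the following holds with probability tending to $1$ as $M\to\infty$. Every probability measure $\xi$ that is carried by a unit cube and by a translate of $W^\perp$, and has $H_M(\xi)\ge\epsilon M$, satisfies
\[
H_M(\xi*\nu_\omega)\ge(\alpha+\delta)M.
\]
\end{lem}

\begin{proof}
Put $\epsilon'=\epsilon/3d$. We choose $j$, $1/\eta$, $m$, $K$, $k$ in this order, each large in terms of $\epsilon$, $c$ and the preceding ones. Then we let $M\to\infty$.

Call $u<M$ \emph{active} if $H_{u+m+j|u+m}(\xi)\ge\epsilon j/2$. By \eqref{tel} there are at least $\epsilon'M$ active scales. Fix one, and let $x,x'$ have law $\xi$, lie in the same cube of side $\lambda^{u+m}$, and be independent given that cube. Then
\[
\epsilon j/2\le H([x]_{u+m+j}\mid x')\le O(1)+dj\,\PP\big(|x-x'|\ge\lambda^{u+m+j}\big).
\]
So the last probability is at least $\epsilon'$.

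Since $\xi=\EE\frac12(\delta_x+\delta_{x'})$, the measure $\xi^{*k}$ is a mixture of translates of the laws of $\sum_{l\le k}e_lv_l$. Here the $e_l\in\{0,1\}$ are fair coins, and we have conditioned on independent copies $v_l$ of $x-x'$. By the law of large numbers and the pigeonhole principle, with probability at least $1-\eta$ some $K$ of the $v_l$ lie within $\lambda^{u+m}/K$ of a vector $v\in W^\perp$ with
\[
\lambda^{u+m+j}\le|v|\ll\lambda^{u+m}.
\]
Condition also on the coins of the other $v_l$. Up to a translation and an error $\lambda^{u+m}$, the sum is now $v$ times a binomial variable with $K$ trials. Apart from mass $\eta$, the binomial law is a mixture of uniform laws on blocks of $\Lambda^m$ consecutive integers.

Let $\zeta_v$ be uniform on $\{0,v,\dots,(\Lambda^m-1)v\}$. For any $\nu$ with support of diameter $O(1)$, we may first reveal the projection along $v$ and then condition on the summand with law $\lambda^u\nu$. This gives
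\[
H_{u+m|u}(\zeta_v*\lambda^u\nu)\ge H_m(\pi_{\R v}\nu)+m-j-O(1).
\]
By concavity, for active $u$,
\[
H_{u+m|u}(\xi^{*k}*\lambda^u\nu)\ge\inf_{\ell\subset W^\perp} H_m(\pi_\ell\nu)+m-O(j+\eta m).
\]
For every $u$, the left side is at least $H_m(\nu)-O(1)$.

Let $\Omega'$ be the set where $H_m(\nu_\omega)\ge(\alpha-\eta)m$ and $\inf_\ell H_m(\pi_\ell\nu_\omega)\ge(\alpha-1+c)m$. By Lemma \ref{CONC}, $\PP(\Omega')\ge1-\eta$. By the mean ergodic theorem, $\sum_{u<M}\PP(T^u\omega\notin\Omega'\mid\cP)\le2\eta M$ with probability tending to $1$. This event does not involve $\xi$. On it, \eqref{tel} and \eqref{local} give
\[
H_M(\xi^{*k}*\nu_\omega)/M\ge\alpha+c\epsilon'-O(\eta+j/m)-o(1)\ge\alpha+c\epsilon'/2.
\]
Now \eqref{KV} and Lemma \ref{CONC} prove the claim with $\delta=c\epsilon'/3k$.
\end{proof}

We deduce that $\pi_WS_n$ has almost no entropy below its own scale $\lambda^n$.

\begin{prop}\label{FINE}
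For every integer $C\ge2$ we have $H_{Cn}(\pi_WS_n\mid\tau)\le\alpha n+o(n)$.
\end{prop}

\begin{proof}
Write $X=\pi_WS_n$ and $Z=\pi_WY$. Fix $\epsilon>0$, take $\delta$ from Lemma \ref{INC}, and let $M$ be large. For $n\le u<Cn$, let $\mathcal F_u$ be generated by $\tau$, $[X]_u$ and $w_{u-n}\circ T^n$. Let $\xi_u$ be the conditional law of $\Lambda^uX$ given $\mathcal F_u$. By \eqref{zoom},
\[
\Lambda^uZ=\Lambda^uX+Z\circ T^u+(\text{an $\mathcal F_u$-measurable vector}).
\]
In particular, $\mathcal F_u$ determines $[Z]_u$ up to $O(1)$ possibilities.

Both $X$ and $\mathcal F_u$ are $T^{-u}\cP$-measurable, and the law of $Z\circ T^u$ given $T^{-u}\cP$ is $\nu_{T^u\omega}$. Let $\nu'$ be its law given only $\tau$ and $w_{u-n}\circ T^n$. Round all vectors to the grid of side $\lambda^M$. By martingale convergence, the expected total variation distance between $\nu_{T^u\omega}$ and $\nu'$ then tends to $0$ as $u-n\to\infty$. So the law of $(\Lambda^uX,Z\circ T^u)$ given $\mathcal F_u$ is close, in the same sense, to $\xi_u\times\nu'$ and hence to $\xi_u\times\nu_{T^u\omega}$. Thus, if $u-n$ is large in terms of $M$,
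\begin{align*}
H([Z]_{u+M}\mid[Z]_u,\tau)&\ge H_{u+M}(Z\mid\mathcal F_u)-O(1)\\
&\ge\EE H_M(\xi_u*\nu_{T^u\omega})-O(1)\ \ge\ M(\alpha+\delta p_u-\eta_M).
\end{align*}
Here $p_u=\PP(H_M(\xi_u)\ge\epsilon M)$, and $\eta_M\to0$ as $M\to\infty$ by Lemmas \ref{CONC} and \ref{INC}. The left sides sum over $u$ to $M\alpha(C-1)n+o(n)$. So for large $M$, and then large $n$, we have $\sum_up_u\le\epsilon n$.

Let $\mathcal B$ be generated by $\tau$ and $w_{Cn}\circ T^n$. Then
\[
H([X]_{u+M}\mid[X]_u,\mathcal B)\le\EE H_M(\xi_u)\le M(\epsilon+dp_u).
\]
Summing over $u$ gives
\[
H_{Cn}(X\mid\mathcal B)\le H_n(X\mid\tau)+O(C\epsilon n)\le\alpha n+O(C\epsilon n).
\]
By \eqref{indep}, $I(w_n;w_{Cn}\circ T^n\mid\tau)=o(n)$. We may therefore replace $\mathcal B$ by $\tau$ and let $\epsilon\to0$.
\end{proof}

\subsection{Finding the rational subspace}\label{rational}
Write $\angle(R)=\|\pi_W|_R\|$, so that $\angle(R)=0$ means $R\subset W$. We regard each $\R^{d_i}$ as a subspace of $E$.

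\begin{lem}\label{APPROX}
There are split rational subspaces $L_n$ of height at most $\Lambda^{2n}$ such that $f(L_n)\to f(W)$ and $\angle(L_n)=O_C(\lambda^{Cn})$ for every $C$.
\end{lem}

\begin{proof}
Let $L_{n,C}$ be the span of all $v\in\bigcup_i\Z^{d_i}$ with $|v|\le\Lambda^{2n}$ and $|\pi_Wv|\le\lambda^{Cn}$.

For a given $\tau$ and large $n$, any two values of $S_n$ differ by
\[
\lambda^n\sum_ib_i^{\tau_i'}v_i,\qquad v_i\in\Z^{d_i},\quad|v_i|\le\Lambda^{2n},
\]
where $\tau'=\tau\circ T^n$. There are $O(\Lambda^{2dn})$ tuples $(v_i)$. By Lemma \ref{ROT}(2) there is a constant $C_0$ such that, with probability tending to $1$, all of them satisfy
\[
\Big|\sum_ib_i^{\tau_i'}\pi_Wv_i\Big|\ge\lambda^{C_0n}\max_i|\pi_Wv_i|.
\]
Fix an integer $C'\ge C+C_0+2$. For such $\tau$, two values of $S_n$ with the same $[\pi_WS_n]_{C'n}$ differ by an element of $L=L_{n,C}$. Proposition \ref{FINE} therefore bounds the entropy of the exact value of $\pi_LS_n$:
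\[
H(\pi_LS_n\mid\tau)\le\alpha n+o(n).
\]
Since $S_{mn}=\sum_{l<m}\lambda^{ln}S_n\circ T^{ln}$, we have $h(L)\le H(\pi_LS_n\mid\tau)/n$. Hence $f(L_{n,C})\ge f(W)-o(1)$ for each fixed $C$.

Put $L_n=L_{n,C(n)}$, where $C(n)\to\infty$ slowly enough. Section \ref{cramer} gives the bound on $\angle(L_n)$, and \eqref{f3} gives $f(L_n)\to f(W)$.
\end{proof}

Call a sequence $(R^k)$ of split rational subspaces of equal dimension \emph{admissible} if $f(R^k)\to f(W)$ and there are $B_k\to\infty$ such that $R^k$ has height at most $B_k$ and $\angle(R^k)=O_C(B_k^{-C})$ for every $C$. A subsequence of $(L_n)$ is admissible. Choose an admissible sequence of least dimension, and put $\epsilon_k=\angle(R^k)$.

Suppose that $\epsilon_k>0$ for all large $k$. Choose $n=n(k)$ so that
\[
B:=\Lambda^{2n}\asymp\epsilon_k^{-1/(2d+2)}.
\]
For large $k$ we have $B\ge B_k$ and $\angle(L_n)<\epsilon_k$. Thus $R^k\cap L_n$ is a proper subspace of $R^k$. By Section \ref{cramer},
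\[
\angle(R^k+L_n)\ll B^{d+1}\epsilon_k\to0.
\]
Now \eqref{f2} and \eqref{f3} give $f(R^k\cap L_n)\to f(W)$. Also, $R^k\cap L_n$ has height at most $B^{O(1)}$, and $\angle(R^k\cap L_n)\le\angle(L_n)$. So a subsequence of these intersections is admissible and has smaller dimension, which is a contradiction.

Hence $R^k\subset W$ for infinitely many $k$. By \eqref{f1}, the largest split rational subspace $R$ of $W$ satisfies $f(R)=f(W)$. This proves Theorem \ref{ERG}.

\subsection{From measures to sets}
The following averaging argument goes back to Furstenberg \cite{Fu}.

\begin{lem}\label{VAR}
For $n$ in an infinite set, let $\mu_n$ be a probability measure on $\Omega$ under which $\tau$ is a constant in $[0,1)^r$ and $\pi_UY$ lies in $O(1)$ balls of radius $\lambda^n$. Suppose that $H_{\mu_n}(w_n)/n\to\gamma$ and that $\PP_n=\frac1n\sum_{j<n}T^j\mu_n$ converges weakly to $\PP$. Then $\PP$ is invariant and has $f(U)\ge\gamma$.
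\end{lem}

\begin{proof}
Each $\tau_i$ is uniformly distributed under $\PP$. So $T$ is continuous $\PP$-almost everywhere, and $\PP$ is invariant.

Fix $m$ and a finite partition $\cQ$ of the range of $\tau$ into boxes. At the cost of $O(1)$, translate the grid of side $\lambda^m$ so that $\pi_UY$ avoids its boundaries $\PP$-almost surely. For $j\le n-m$, the word $w_j$ confines $\pi_UY\circ T^j$ to $O(1)$ cubes of this grid under $\mu_n$. Therefore
\[
H_{\mu_n}(w_m\circ T^j\mid w_j)\le H_{T^j\mu_n}(w_m\mid[\pi_UY]_m,\cQ)+O(1).
\]
The left sides sum to $mH_{\mu_n}(w_n)+O(m^2)$. Using concavity of conditional entropy and letting $n\to\infty$, we get
\[
\gamma m\le H_\PP(w_m\mid[\pi_UY]_m,\cQ)+O(1).
\]
Refining $\cQ$ gives $\gamma m\le f_m(U)+O(1)$.
\end{proof}

We can now prove Theorem \ref{DYN}. Let
\[
\gamma=\limsup_{n\to\infty}\frac1n\log\sup_{t_i\in[1,b_i)}N_U(t_1A_1\times\dots\times t_rA_r,\lambda^n).
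\]
Along a subsequence, choose $\Lambda^{\gamma n+o(n)}$ points of $\Omega$ with a common $\tau$ and distinct words $w_n$, such that $Y\in\prod b_i^{\tau_i}A_i$ and $\pi_UY$ lies in a single ball of radius $\lambda^n$. Let $\mu_n$ be uniform on them. The condition $Y\in\prod b_i^{\tau_i}A_i$ is closed and preserved by $T$. By Lemma \ref{VAR} and the ergodic decomposition, it holds almost surely for some ergodic measure with $f(U)\ge\gamma$.

For this measure, counting cubes gives $f(R)\le\sum\dim_{R_i}A_i$ for every split rational $R$. So Theorem \ref{ERG} provides an $R$ with
\[
\gamma\le\sum_i\dim_{R_i}A_i-\dim R+\dim(R\cap U).
\]
Since $\dim_U\prod A_i\le\gamma$, this and Section \ref{easy} prove both assertions. \qed

\section{Finishing the proof of Theorem \ref{MAIN}}\label{LOWER}

It remains to prove the lower bound for two primes. Let $(b_1,b_2)=(p,q)$, $d_1=d_2=2$ and $s=s_p+s_q\in(3,4)$. Fix $0<\epsilon<s-3$.

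We construct corners from large scales to small ones. When the two gaskets are in a favourable relative position, there are many ways to continue. In any position, Lemma \ref{THREE} gives three ways. Its role resembles that of the digit argument in \cite{EGRS} and of thickness in \cite{Y2}. Theorem \ref{ERG} will show that this small amount of branching forces most positions to be favourable.

Let $\Lambda$ be a large power of a prime $\Lambda_0\ne p,q$. \emph{In this section, implied constants do not depend on $\Lambda$.} Let $\mathsf m$ be the Haar measure of the group $\Gamma$ associated with $\Lambda_0$. The group associated with $\Lambda$ is a union of connected components of this one, so its Haar measure is $\ll\mathsf m$.

\subsection{Rich and poor positions}
Let $\Theta_\tau$ be the law of $p^{\tau_1}y-q^{\tau_2}y'$, where $y\in G_p$ and $y'\in G_q$ have independent, uniformly chosen allowed digits. Let $v,v'$ be the truncations of $y,y'$ after $k_1(1),k_2(1)$ digits. The pair $(v,v')$ is uniform on $\asymp\Lambda^s$ values. Fix a smooth probability density $\phi$ supported in $[\frac14,\frac12]\times[-\frac12,-\frac14]$, and put
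\[
g_\Lambda(\tau,z)=\Lambda^2\,\EE\,\phi\big(\Lambda(z-p^{\tau_1}v+q^{\tau_2}v')\big).
\]
The next lemma uses the Fourier argument of Kaufman \cite{Ka} and a density argument in the spirit of \cite{MS}.

\begin{lem}\label{DENS}
For $\mathsf m$-almost every $\tau$, the measure $\Theta_\tau$ has a density $g(\tau,\cdot)$ that is positive Lebesgue almost everywhere on its support. As $\Lambda\to\infty$, we have $g_\Lambda\to g$ in $L^2(\mathsf m\times\mathrm{Leb})$.
\end{lem}

\begin{proof}
Let $\delta\ge\lambda$. The law $\mu$ of $v$ gives mass $O(\delta^{s_p})$ to each ball of radius $\delta$. The law $\mu'$ of $v'$ gives mass $O(\delta^{s_q-1})$ to each strip of width $\delta$. Hence for $B\ge1$ and $|\xi_0|\asymp B$,
\[
\int_{|\xi|\ll B}|\widehat\mu(\xi)|^2d\xi\ll\frac{B^2}{\min(B,\Lambda)^{s_p}},\qquad
\int_{1/p}^q|\widehat{\mu'}(t\xi_0)|^2dt\ll\frac1{\min(B,\Lambda)^{s_q-1}}.
\]
For fixed $\Lambda$, each $k_i(1)$ takes two values. After rescaling $\xi$ by $p^{\tau_1}$, Lemma \ref{ROT}(1) and the decay of $\widehat\phi$ give
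\[
\int\!\!\int_{B\le|\xi|\le2B}|\widehat{g_\Lambda}(\tau,\xi)|^2\,d\xi\,d\mathsf m\ll\frac{B^2\min(1,\Lambda/B)^4}{\min(B,\Lambda)^{s-1}}\le B^{3-s}.
\]
This is summable over dyadic $B$. Also $\widehat{g_\Lambda}(\tau,\xi)\to\widehat{\Theta_\tau}(\xi)$ boundedly. So $g$ exists and $g_\Lambda\to g$ in $L^2$.

Let $a(\tau)>0$ be the area of $\{g(\tau,\cdot)>0\}$, and let $\tau(n)$ be the orbit of $\tau$ under the rotation associated with $\Lambda_0$. By recurrence, $\limsup a(\tau(n))>0$ almost surely. The measure $\Theta_\tau$ is a finite average of translates of $\Lambda_0^{-n}\Theta_{\tau(n)}$. Therefore $\{g(\tau,\cdot)>0\}$ has positive upper density at every point of the support of $\Theta_\tau$. The Lebesgue density theorem completes the proof.
\end{proof}

Let $c_0>0$ be a small constant. Let $\cQ$ be a finite partition of the range of $\tau$ into boxes of diameter at most $c_0\lambda$ on which $k_1(1)$ and $k_2(1)$ are constant. A \emph{cell} is a product $Q\times J$, where $Q\in\cQ$ and $J$ is a square of the grid of side $c_0\lambda$. A pair $(v,v')$ \emph{fits} the cell if
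\begin{equation}\label{fit}
\Lambda(z-p^{\tau_1}v+q^{\tau_2}v')\in[0,\tfrac34]\times[-\tfrac34,0]\quad\text{for all }(\tau,z)\in Q\times J.
\end{equation}
The cell is \emph{rich} if there is a list of at least $\Lambda^{s-2-\epsilon}$ fitting pairs whose first members are $10pq\lambda$-separated. We fix one such list for each rich cell. The other cells are \emph{poor}.

Any pair that contributes to $g_\Lambda$ at some point of a cell fits that cell. Only $O(1)$ fitting pairs have $v$ in a given ball of radius $10pq\lambda$. So $g_\Lambda\ll\Lambda^{-\epsilon}$ on poor cells. If a cell meets $\Sigma=\{(\tau,z):z\in\operatorname{supp}\Theta_\tau\}$, then each of its points has $z$ within $O(\lambda)$ of $\operatorname{supp}\Theta_\tau$. By Lemma \ref{DENS}, there are positive numbers $\eta_\Lambda\to0$ such that
\begin{equation}\label{poor}
(\mathsf m\times\mathrm{Leb})\big(\text{union of the poor cells meeting }\Sigma\big)\le\eta_\Lambda.
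\end{equation}

\subsection{A random corner}
Let $n$ be large and put $\rho_j=\Lambda^{n+1-j}$ for $0\le j\le n$. Define $\tau^j\in[0,1)^2$ by requiring $b_i^{\tau^j_i}\rho_j$ to be a power of $b_i$. Then $\tau^j\in\Gamma$ and $\tau^{j+1}=\tau^j+\vartheta$. We construct random corners $P_j$ of size $\rho_j/4$, starting from $P_0=(0,0)$.

Suppose that $P_j$ has been chosen. The union $\bigcup_{a\in\cG_p}p^k(a+G_p)$ does not depend on $k$, and it contains the edges of all $p$-triangles. So for $i=1,2$ we can choose a $b_i$-triangle of side $b_i^{\tau_i^j}\rho_j$ whose vertex $a_i$ satisfies $P_j\in a_i+b_i^{\tau^j_i}\rho_jG_{b_i}$. Put $z_j=(a_2-a_1)/\rho_j$. Then $(\tau^j,z_j)\in\Sigma$, and we look at the cell containing this point.

\begin{itemize}
\item If the cell is rich, choose $(v,v')$ uniformly from its list. Consider the two triangles of the next level with vertices $a_1+\rho_jp^{\tau_1^j}v$ and $a_2+\rho_jq^{\tau^j_2}v'$. Their sides are at least $\rho_{j+1}$. By \eqref{fit}, the bottom edge of the first meets the left edge of the second in a corner $P_{j+1}$ of size $\rho_{j+1}/4$.
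\item If the cell is poor, choose $P_{j+1}$ uniformly from the three corners given by Lemma \ref{THREE}.
\end{itemize}

For large $\Lambda$ we have $|P_n-P_j|\le2pq\rho_j$, and the choices for $P_{j+1}$ are $9pq\rho_{j+1}$-separated. So $P_n$ determines all the $P_j$. If $n_j$ is the number of choices at step $j$, then
\begin{equation}\label{tree}
H(P_n)=\sum_{j<n}\EE\log n_j.
\end{equation}
Every value of $P_n$ lies in $\cG_p\cap\cG_q$ and has length $O(\Lambda^{n+1})$. It therefore suffices to show that, for all large $\Lambda$,
\begin{equation}\label{goal}
\gamma:=\liminf_{n\to\infty}H(P_n)/n\ge s-2-2\epsilon.
\end{equation}

A strip of width $5pq\rho_{j+1}$ contains at most two thirds of the choices for $P_{j+1}$. In a poor cell this is Lemma \ref{THREE}. In a rich cell the strip contains $O(\Lambda)$ choices, and $s-2-\epsilon>1$. Iterating, for $j+m\le n$,
\begin{equation}\label{strip}
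\PP\big(P_n\text{ lies in a given strip of width }\rho_{j+m}\mid P_j\big)\le(2/3)^m.
\end{equation}

\subsection{Poor positions are rare}
Encode $P_n$ as the point $\omega\in\Omega$ with $\tau=\tau^0$ whose $i$th sequence is the terminating base $b_i$ expansion of $P_n/(b_i^{\tau_i^0}\rho_0)$. The $i$th component of $Y\circ T^j$ is then $(P_n-a_i')/\rho_j$, where $a_i'$ is the lower left vertex of the grid square of side $b_i^{\tau_i^j}\rho_j$ containing $P_n$. The pair $(a_1',a_2')$ determines both the past of $T^j\omega$ and $\pi_\Delta Y\circ T^j$. Given $P_j$, it takes $O(1)$ values.

Let $\mu_n$ be the law of $\omega$. By separation, $H_{\mu_n}(w_n)=H(P_n)+O(1)$. Pass to a subsequence along which $H(P_n)/n\to\gamma$ and $\PP_n\to\PP$. By Lemma \ref{VAR}, the measure $\PP$ is invariant and has $f(\Delta)\ge\gamma$.

\begin{lem}\label{FULL}
For this measure, $f(E)=f(\Delta)+2$.
\end{lem}

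\begin{proof}
Choose $j<n$ uniformly, and let $\kappa$ be the conditional law of $T^j\omega$ given $P_j$. Along a further subsequence, this random measure converges in distribution to a random measure with mean $\PP$. Two properties pass to the limit. First, the pair formed by the past and $\pi_\Delta Y$ takes $O(1)$ values. Second, by \eqref{strip}, the first component of $Y$ lies in any open strip of width $\lambda^m$ with probability $O((2/3)^m)$.

Split the limit measure according to the value of that pair. This expresses $\PP$ as a mixture of measures $\kappa'$ under which the past and $\pi_\Delta Y$ are constant, and which give the above strips mass $O_{\kappa'}((2/3)^m)$. The ergodic component is a function of the past. So almost every component of $\PP$ is also such a mixture.

Fix such a component and a line $V\subset\R^2$. The cube $[\pi_{\Delta_V}Y]_m$ confines the first component of $Y$ to a strip of width $O(\lambda^m)$. By concavity and Fatou's lemma,
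\[
f(\Delta)-f(\Delta_V)=\lim_{m\to\infty}\frac1mH\big([\pi_{\Delta_V}Y]_m\mid[\pi_\Delta Y]_m,\tau\big)\ge\log\tfrac32>0.
\]
So the subspace $R$ given by Theorem \ref{ERG} for $U=\Delta$ contains $\Delta$. Since $R$ is split, $R=E$. This proves the identity for almost every component, and hence for $\PP$.
\end{proof}

It follows that
\begin{equation}\label{low}
\gamma+2\le f(E)\le H_\PP(w_1\mid\cQ)=\lim_nH_{\PP_n}(w_1\mid\cQ).
\end{equation}
We bound the right side from the construction. Choose $j<n$ uniformly, and let $Q\times J$ be the cell of $(\tau^j,z_j)$.

We claim that this cell, together with the chosen pair $(v,v')$ if the cell is rich, leaves $O(1)$ possibilities for $w_1\circ T^j$. We have $P_n=P_{j+1}+O(\lambda\rho_j)$, and $a_i'$ is one of $O(1)$ grid points near $a_i$. So it is enough to know the vectors $(P_{j+1}-a_i)/\rho_j$ to accuracy $O(\lambda)$, up to $O(1)$ alternatives. In a rich cell they are given by $(v,v')$. In a poor cell, $P_{j+1}$ is a corner of size $\gg\rho_j$. It is therefore the crossing of a line of a $p$-adic grid with a line of a $q$-adic grid, both of mesh $\gg\rho_j$. There are $O(1)$ such lines nearby, and the cell gives their relative positions to accuracy $O(\lambda\rho_j)$. This proves the claim.

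A bounded number of possibilities has entropy $O(1/\ln\Lambda)$. So by the claim and \eqref{tree},
\[
H_{\PP_n}(w_1\mid\cQ)\le H(J\mid Q)+H(P_n)/n+O(1/\ln\Lambda).
\]
Comparing with \eqref{low}, we obtain
\begin{equation}\label{spread}
\liminf_n H(J\mid Q)\ge2-O(1/\ln\Lambda).
\end{equation}

We may assume that the probability that $Q\times J$ is poor converges to some $\beta$. There are $O(\Lambda^2)$ possible squares $J$. The points $\tau^j$ equidistribute in $\Gamma$. So by \eqref{poor}, the number of poor cells over $Q$ that meet $\Sigma$ has mean $O(\eta_\Lambda\Lambda^2)$ in the limit. Conditioning on whether the cell is poor and applying Jensen's inequality, we find
\[
\limsup_n H(J\mid Q)\le2+\frac{\beta\ln\eta_\Lambda+O(1)}{\ln\Lambda}.
\]
Together with \eqref{spread}, this gives $\beta\ll1/\ln(1/\eta_\Lambda)$, which tends to $0$ as $\Lambda\to\infty$. By \eqref{tree}, $\gamma\ge(1-\beta)(s-2-\epsilon)$. This proves \eqref{goal} and completes the proof of Theorem \ref{MAIN}. \qed

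\section{Further remarks and related problems}

\subsection{Three or more primes}
Section \ref{LOWER} uses the fact that two edges can be made to cross. Three edges in general position have no common point, so the construction does not extend to three primes. For $D=105$, Theorem \ref{MAIN} gives the upper exponent $1.0259\ldots$. The matching lower bound is a planar counterpart of Graham's question on whether $\binom{2n}{n}$ is coprime to $105$ infinitely often. See \cite{EGRS,Po,BC}.

\subsection{Self-similar measures}
Theorem \ref{DYN} is also of interest for $r=1$. Let $b\ge2$ be an integer and let $t=(t_1,\dots,t_m)\in\R^m$. Suppose that for each $n$, the $m^n$ sums $\sum_{k=1}^nt_{i_k}b^{-k}$ are distinct. Let $A\subset\T^m$ consist of the points whose base $b$ digits are standard basis vectors, and let $U=t^\perp$.

If $R\subset U$ is rational, then $\pi_R\Z^m$ is a lattice, and the assumption gives $\dim_RA=0$. Any other $R$ contributes at most $\log_bm-1$ to \eqref{formula}. Hence the self-similar measure with these digits and equal weights satisfies
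\[
\mu(B(x,\delta))\ll_\epsilon\delta^{\min(1,\log_bm)-\epsilon}\quad\text{for all }x.
\]
Shmerkin \cite{Sh} proved this under exponential separation. Without that hypothesis, the corresponding formula for the dimension of $\mu$ is due to Rapaport \cite{Ra}.

\subsection{The error term}
Our proof gives no rate for the term $o(1)$ in Theorem \ref{MAIN}.

\begin{ques}
Is $F_6(N)/N^{\log_23+\log_36-2}$ bounded above and below by positive constants?
\end{ques}

\end{document}
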